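\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\tame}{\theta\ \mathrm{tame}}

\begin{document}
\title{A pruned hypertree and the sharp threshold for counting independent sets in linear hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper locates the computational threshold for approximately counting independent sets in $k$-uniform linear hypergraphs, up to a factor $1+o(1)$ as $k$ grows. The threshold is at maximum degree $\kappa2^k$, for an explicit constant $\kappa=1.467\ldots$. Below it the Glauber dynamics mixes rapidly on every such hypergraph, and above it there is no efficient approximation scheme unless $\mathrm{NP}=\mathrm{RP}$. Earlier algorithms required degree $O(2^k/k^2)$, and the infinite regular hypertree loses uniqueness at degree of order $2^k/k$. Thus counting remains tractable far into the non-uniqueness region. The proof works with the nearly full hyperedges of a single configuration, and carries out in mean square a recursion resembling that of Nair and Tetali.
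\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how large the degrees of a linear hypergraph can be before its independent sets become hard to count approximately. A hypergraph is \emph{linear} if any two hyperedges share at most one vertex, and a set of vertices is \emph{independent} if it contains no hyperedge. Let $\xi=0.27846\ldots$ be the positive solution of $\xi=e^{-1-\xi}$, and put
\[
c_*=\frac{(1+\xi)^2}{\xi}=5.869\ldots,\qquad \kappa=\frac{c_*}{4}=1.467\ldots.
\]
We show that for $k$-uniform linear hypergraphs of maximum degree $\Delta$, the problem passes from tractable to intractable at $\Delta=(\kappa+o(1))2^k$ (Theorem~\ref{thm:main}).

For graphs, the corresponding threshold is the uniqueness threshold of the infinite regular tree \cite{wei06,ss14,gsv16}. For hypergraphs, algorithms have been obtained by path coupling \cite{bdk08} and by correlation decay \cite{ll15,bgggs19}. Without the linearity assumption the threshold has order $2^{k/2}$, by the hardness result of \cite{bgggs19} and the mixing result of Hermon, Sly and Zhang \cite{hsz19}. In the linear case \cite{hsz19} proves rapid mixing for $\Delta\le c2^k/k^2$, which is the best range known to us; see \cite{qwz22,fgwwy23} for perfect sampling and deterministic counting. Qiu and Wang \cite{qw24} proved hardness for $\Delta>2.5\cdot2^k$. The uniqueness threshold of the regular hypertree, of order $2^k/k$ \cite{bgggs19}, lies between these bounds. These works left open even the order of the computational threshold.

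Part of our argument resembles the correlation decay (CD) hypertree of Nair and Tetali \cite{nt07}, which extends the tree of Weitz \cite{wei06}. A vertex is split into one copy for each of its hyperedges, and the copies are switched one at a time. The usual way to use this construction is to bound the influence of a worst-case boundary, and that cannot succeed beyond uniqueness. We work inside a single configuration, and keep only the hyperedges that are nearly full there. Locally these almost always form a genuine hypertree. Blocking these hyperedges one at a time then gives a path in the space of independent sets, whose cost is controlled by a Dirichlet form.

The second part of the paper turns this into a spectral gap, through the discrete Bochner identity of \cite{bcdp06} (see also \cite{kko13}). That the least eigenvalue of an interaction can give mixing beyond uniqueness was shown for the hard-core model on random regular graphs in \cite{cccyz25}; see also \cite{gjmpps26}. Here each hyperedge contributes a square minus a diagonal term. Keeping the square gains a factor of order $k$, and the recursion on the pruned hypertree gives the constant. Our hardness proof is the reduction of \cite{qw24} with its threshold evaluated exactly, so the new content lies on the algorithmic side.

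We begin by constructing the pruned hypertree and proving two telescoping estimates on it.

\section{Preliminaries}

Fix $c\in(0,c_*)$. Let $H$ be a $k$-uniform linear hypergraph on a finite set $V$, of maximum degree at most $\Delta\le c2^{k-2}$, and let $\Omega$ be its family of independent sets. Put
\[
m=k-1,\qquad q=\binom m2,\qquad J=\lceil\log k\rceil,\qquad K=2J+5,
\]
so that $\Delta2^{-m}\le c/2<3$. All asymptotics are as $k\to\infty$, uniformly in $H$ and in the function $f$ below. We write $+$ and $-$ for adding and removing one element of a set.

Let $\cF$ be a family of sets closed under taking subsets. A \emph{step} of $\cF$ is a pair $(\zeta-x,\zeta)$ with $x\in\zeta\in\cF$. For $g:\cF\to\mathbb R$ put
\[
\nabla_xg(\zeta)=g(\zeta)-g(\zeta-x),\qquad \|g\|^2=\sum_{\zeta\in\cF}g(\zeta)^2,\qquad \cE(g)=\sum_{\text{steps}}(\nabla_xg(\zeta))^2.
\]
Let $L_\cF$ be the Laplacian of the graph formed by the steps, so that $\cE(g)=\langle g,L_\cF g\rangle$. We wish to bound the spectral gap of $L=L_\Omega$.

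Fix $f:\Omega\to\mathbb R$. For $v\in V$ let $\Omega_v=\{\eta\subseteq V-v:\eta+v\in\Omega\}$, and define $\omega_v(\eta)=f(\eta+v)-f(\eta)$ on $\Omega_v$. Put
\[
\cN=\sum_v\|\omega_v\|^2=\langle f,Lf\rangle,\qquad \cD=\sum_v\cE(\omega_v).
\]
A quantity is \emph{negligible} if it is $o(1)(\cN+\cD)$.

\begin{definition}
A \emph{frame} is a set $\theta\subseteq V$ that contains exactly one hyperedge, denoted by $E=E(\theta)$. For $S\subseteq E$ we write $\theta_S=\theta\setminus S$, and abbreviate $\theta_{\{u,v\}}$ to $\theta_{uv}$. Note that $\theta_S\in\Omega$ whenever $S\neq\emptyset$.
\end{definition}

The following is the Bochner identity of \cite{bcdp06} in our setting. Sums over $u\ne v$ run over ordered pairs.

\begin{lemma}\label{lem:bochner}
$\displaystyle \|Lf\|^2=2\cN+\cD+\sum_\theta\sum_{u\ne v\in E}\omega_u(\theta_{uv})\,\omega_v(\theta_{uv})$.
\end{lemma}

\begin{proof}
Expand $(Lf)(\eta)^2$ over ordered pairs of steps at $\eta$. Equal steps contribute $2\cN$. Distinct steps, in directions $u$ and $v$, span three corners of a square. If all four corners lie in $\Omega$, then their contributions add up to twice the square of the mixed second difference of $f$. This is also what the square contributes to $\cE(\omega_u)+\cE(\omega_v)$. Otherwise the missing corner is the top one, $\theta$. Every hyperedge inside $\theta$ contains both $u$ and $v$, so $\theta$ is a frame by linearity, and $\eta=\theta_{uv}$.
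\end{proof}

For a frame $\theta$ and distinct $u,v\in E$, define
\[
a_u=\avg_{\{v,w\}\subseteq E-u}\omega_u(\theta_{uvw}),\qquad b_{uv}=\avg_{w\in E-u-v}\nabla_w\omega_u(\theta_{uv}),
\]
and define $r_{uv}$ by $\omega_u(\theta_{uv})=a_u+b_{uv}+r_{uv}$. The dependence on $\theta$ is suppressed. Let $\cD(\theta,u)$ be the part of $\cE(\omega_u)$ coming from steps between the sets $\theta_{S+u}$, where $\emptyset\ne S\subseteq E-u$. A step $(\zeta-x,\zeta)$ of $\Omega_u$ arises from at most one frame, since $u,x$ determine $E$, and $\theta=\zeta\cup E$. Hence $\sum_{\theta,u}\cD(\theta,u)\le\cD$.

\begin{lemma}\label{lem:cube}
For every frame $\theta$ and $u\in E$:
\begin{itemize}
\item[(a)] $\avg_{S\subseteq E-u,\,|S|=j}(\omega_u(\theta_{S+u})-a_u)^2\le12\cD(\theta,u)/m$ for $1\le j\le m$;
\item[(b)] $\sum_vb_{uv}^2\le\cD(\theta,u)/(k-2)$ and $\sum_vr_{uv}^2\le2\cD(\theta,u)/q$.
\end{itemize}
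\end{lemma}

\begin{proof}
Put $G(S)=\omega_u(\theta_{S+u})$. Grow a uniform $j$-set to $E-u$ by adding the other elements in random order. The move from size $i$ to size $i+1$ is uniform among $n_i=m\binom{m-1}{i}$ steps, and $\sum_i1/n_i\le3/m$. Cauchy--Schwarz with weights $n_i$ gives $\avg_{|S|=j}(G(S)-G(E-u))^2\le3\cD(\theta,u)/m$. The case $j=2$ gives the same bound for $(a_u-G(E-u))^2$, and (a) follows.

The first bound in (b) is Jensen's inequality. For the second, note that $\sum_vr_{uv}=0$ and
\[
r_{uv}-r_{ux}=\frac1{m-1}\sum_{w\ne u,v,x}\bigl(G(\{v,w\})-G(\{x,w\})\bigr).
\]
Passing through $\{v,w,x\}$, and summing over distinct ordered triples, we get
\[
\sum_vr_{uv}^2=\frac1m\sum_{\{v,x\}}(r_{uv}-r_{ux})^2\le\frac1q\sum_{v,w,x}\bigl(G(\{v,w\})-G(\{v,w,x\})\bigr)^2\le\frac{2\cD(\theta,u)}q.\qedhere
\]
\end{proof}

\subsection{The pruned hypertree}

Let $E_1,\dots,E_d$ be the hyperedges at $v$. One level of the CD hypertree of \cite{nt07} gives, for the uniform measure on $\Omega$,
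\[
\frac{\mathbb P(v\in\eta)}{\mathbb P(v\notin\eta)}=\prod_{i=1}^d\bigl(1-\mathbb P_i(E_i-v\subseteq\eta)\bigr).
\]
Under $\mathbb P_i$ the first $i-1$ copies of $v$ are occupied and the others are not. If the spins in each $E_i-v$ were independent, with marginals $p_u$, this would read approximately
\begin{equation}\label{eq:bp}
p_v=\frac1{1+e^{h_v}},\qquad h_v=\sum_{E\ni v}\prod_{u\in E-v}p_u.
\end{equation}
Belief propagation of this kind is used for non-existence probabilities in \cite{jpps26}. We do not assume \eqref{eq:bp}. It only suggests reading a field $h_v$ off a configuration, by counting the hyperedges at $v$ that lack two vertices.

Call a family of hyperedges \emph{connected} or \emph{acyclic} if its vertex--hyperedge incidence graph is so.

\begin{definition}
A frame $\theta$ is \emph{tame} if every connected family of at most four hyperedges that includes $E$, and whose members each have at most $K$ vertices outside $\theta$, is acyclic.

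For $u\in E$, let $Q_u(\theta)$ be the set of hyperedges $F\ni u$ with $|F\setminus\theta|=2$ and $(\theta\cup F)-u\in\Omega$. We call $F\setminus\theta$ the \emph{pair} of $F$. The \emph{pruned hypertree} of a tame frame consists of $E$ and $Q(\theta)=\bigcup_{u\in E}Q_u(\theta)$. For $B\subseteq Q(\theta)$ and $S\subseteq E$ put
\[
\theta^B=\theta\cup\bigcup_{F\in B}F,\qquad \theta^B_S=\theta^B\setminus S,\qquad h_u(\theta)=\frac{1+|Q_u(\theta)|}q.
\]
For $\eta\in\Omega_v$, let $P_v(\eta)$ be the set of hyperedges $E\ni v$ with $|(E-v)\setminus\eta|=2$ and $\eta\cup(E-v)\in\Omega$. Put $h_v(\eta)=|P_v(\eta)|/q$.
\end{definition}

By linearity, $\eta\cup E$ is a frame for each $E\in P_v(\eta)$. So for fixed $v$, setting $\eta=\theta_{vww'}$ gives a bijection
\begin{equation}\label{eq:bij}
\bigl\{(\theta,\{w,w'\}):v\in E(\theta),\ \{w,w'\}\subseteq E(\theta)-v\bigr\}\longleftrightarrow\bigl\{(\eta,E):\eta\in\Omega_v,\ E\in P_v(\eta)\bigr\}.
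\end{equation}

Adding the pair of $F\in Q_u(\theta)$ blocks the copy of $u$ in $F$. The next lemma says that in a tame frame different copies can be blocked without interfering.

\begin{lemma}\label{lem:glue}
Let $\theta$ be tame.
\begin{itemize}
\item[(a)] The pairs of the members of $Q(\theta)$ are disjoint. If $B\subseteq Q(\theta)$ and $|B|\le J+1$, then the hyperedges inside $\theta^B$ are exactly $E$ and the members of $B$.
\item[(b)] If $\eta=\theta_{vww'}$, then $P_v(\eta)=Q_v(\theta)+E$, and so $h_v(\eta)=h_v(\theta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Two members with intersecting pairs would either violate linearity or form a cycle with $E$. Let $F_0\ne E$ be a hyperedge inside $\theta^B$. It meets the pair of some $F\in B$, say with $F\in Q_u(\theta)$. If it also met the pair of another $F'\in B$, then $\{E,F,F',F_0\}$ would contain a cycle. So $F_0\subseteq\theta\cup F$, which forces $u\in F_0$. Linearity gives $F_0=F$.

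In (b) the inclusion $\supseteq$ is clear. Suppose that $F\in P_v(\eta)-E$ and that $(\theta\cup F)-v$ contains a hyperedge $F_0$. Then $F_0$ meets $F\setminus\theta$, and it contains $w$ or $w'$. So $E,F,F_0$ form a cycle, which is excluded.
\end{proof}

\begin{lemma}\label{lem:mult}
Fix a hyperedge $E$, a set $X\subseteq V$ and a vertex $x\notin E$. Let $\theta$ range over tame frames with hyperedge $E$, and $B$ over subsets of $Q(\theta)$ of size at most $J$. Let $F$ range over members of $Q(\theta)\setminus B$ whose pair contains $x$. Then
\[
\sum_{\theta,B:\ \theta^B=X}q^{-|B|}\le1,\qquad\sum_{\theta,B,F:\ \theta^B+x=X}q^{-|B|}\le1,\qquad\sum_{\theta,B,F:\ \theta^{B+F}=X}q^{-|B|}\le k-2.
\]
\end{lemma}

\begin{proof}
In the first sum, $X$ determines $B$ by Lemma~\ref{lem:glue}(a). The frame is then determined by the pairs of the members of $B$, and each pair has $q$ possibilities.

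In each of the other sums $F$ is the same in all terms. Indeed, if $(\theta,B,F)$ and $(\theta',B',F')$ both occur, then $|F'\setminus\theta|\le2J+3$. Both $F$ and $F'$ meet $E$ and contain $x$, so $F=F'$ by tameness and linearity. Now $B$ is determined as before. The other vertex of the pair of $F$ is determined in the second sum, and has $k-2$ possibilities in the third.
\end{proof}

\subsection{Discarding the other frames}

Frames that are not tame are rare, but $f$ could be concentrated near them. The following inequality charges such concentration to $\cD$.

\begin{lemma}\label{lem:hardy}
Let $U\ge0$ be an increasing function on the subsets of a finite set $W$, and let $\cF\subseteq2^W$ be nonempty and closed under taking subsets. For every $g:\cF\to\mathbb R$,
\[
\sum_{\eta\in\cF}U(\eta)g(\eta)^2\le\cE(g)+\|g\|^2\log\mathbb Ee^U,
\]
where the expectation is over a uniform subset of $W$.
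\end{lemma}

\begin{proof}
Suppose first that $\cF=2^W$. The logarithmic Sobolev inequality of Gross \cite{gro75} states that $\operatorname{Ent}(g^2)\le2^{-|W|}\cE(g)$ under the uniform measure. The claim follows from the entropy inequality $\mathbb E[Ug^2]\le\operatorname{Ent}(g^2)+\mathbb E[g^2]\log\mathbb Ee^U$.

Thus the top eigenvalue $\lambda$ of $U-L_{2^W}$ is at most $\log\mathbb Ee^U$. The operator $|W|+1+U-L_{2^W}$ preserves positive increasing functions. By power iteration from a constant, its Perron eigenfunction $\psi>0$ is increasing. Every step leaving $\cF$ goes upwards, so $(U-L_\cF)\psi\le\lambda\psi$ on $\cF$. Pairing this with a nonnegative top eigenvector of $U-L_\cF$ shows that its eigenvalue is at most $\lambda$.
\end{proof}

Call $(\theta,v)$, with $v\in E$, \emph{regular} if $\theta$ is tame and $|Q_v(\theta)|\le4q$. Put $\cA=\sum_\theta\sum_{v\in E}a_v^2$.

\begin{lemma}\label{lem:rare}
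We have $\cA=O(\cN+\cD)$, and the part $\cA'$ of $\cA$ coming from irregular $(\theta,v)$ is negligible. Moreover, if $\Psi:(0,\infty)\to\mathbb R$ is fixed and bounded below, then
\begin{equation}\label{eq:convert}
\sum_{\tame}\sum_{v\in E}\Psi(h_v(\theta))a_v^2\le\sum_v\sum_{\eta\in\Omega_v}h_v(\eta)\Psi(h_v(\eta))\,\omega_v(\eta)^2+o(1)(\cN+\cD),
\end{equation}
where $h\Psi(h)$ is read as $0$ at $h=0$.
\end{lemma}

\begin{proof}
For $\eta\subseteq V-v$, let $N_v(\eta)$ count the hyperedges $E\ni v$ with $|(E-v)\setminus\eta|\le2$. Let $\cB_v$ be the increasing event that one of the following holds:
\begin{itemize}
\item[$(i)$] $N_v>4q$;
\item[$(ii)$] some connected family of at most four hyperedges covers $v$ and contains a cycle, and each member has at most $K+3$ vertices outside $\eta$.
\end{itemize}
If $(\theta,v)$ is irregular, then every $\theta_{vww'}$ lies in $\cB_v$.

Let $\eta$ be a uniform subset of $V-v$. By linearity $N_v$ is binomial, with mean at most $3(q+k)$. So $(i)$ has probability $o(1)$, and $\mathbb Ee^{tN_v/q}=O(1)$ for each fixed $t$.

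A family as in $(ii)$ contains a sequence $F_1\ni v,F_2,\dots,F_i$, with $i\le4$, in which each term meets the union of its predecessors and $F_i$ does so in at least two vertices. Two vertices determine $F_i$, so there are at most $\Delta(3k\Delta)^{i-2}(3k)^2$ such sequences. Each covers at least $ik-7$ vertices other than $v$, and at most $4(K+3)$ of these may lie outside $\eta$. Hence $(ii)$ has probability at most $k^{O(K)}2^{-k}=o(1)$.

Apply Lemma~\ref{lem:hardy} on $\Omega_v$, first with $U=N_v/q$ and then with $U=t\mathbf 1_{\cB_v}N_v/q$. In the second case $\mathbb Ee^U=1+o(1)$ for every fixed $t$, by Cauchy--Schwarz. As $t$ is arbitrary,
\begin{equation}\label{eq:rare}
\sum_{v,\eta}\frac{N_v}q\,\omega_v^2=O(\cN+\cD),\qquad\sum_{v,\eta}\mathbf 1_{\cB_v}\frac{N_v}q\,\omega_v^2=o(1)(\cN+\cD).
\end{equation}
By Lemma~\ref{lem:cube}(a),
\begin{equation}\label{eq:jensen}
0\le\frac1q\sum_{\{w,w'\}}\omega_v(\theta_{vww'})^2-a_v^2\le\frac{12\cD(\theta,v)}m.
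\end{equation}
Together with \eqref{eq:bij}, these give the claims on $\cA$ and $\cA'$.

Since $\Psi$ is bounded below, replacing $a_v^2$ by the average in \eqref{eq:jensen} lowers the left side of \eqref{eq:convert} by at most $O(\cD/k)$. By \eqref{eq:bij} and Lemma~\ref{lem:glue}(b), the result is the sum of $q^{-1}\Psi(h_v(\eta))\omega_v(\eta)^2$ over all $v$, $\eta$ and $E\in P_v(\eta)$ with $\eta\cup E$ tame. By \eqref{eq:rare}, including the remaining $E\in P_v(\eta)$ lowers this by at most a negligible amount.
\end{proof}

\subsection{Computation on the pruned hypertree}

We now block the copies of a vertex one after another, for two different purposes. The first is to estimate the cross term
\[
T=\sum_\theta\sum_{u\ne v\in E}a_vb_{uv}.
\]
Put $\varphi(h)=(1-e^{-h})/h$. Cauchy--Schwarz alone would give the next lemma with $1$ in place of $\varphi$, which is not enough for the sharp constant.

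\begin{lemma}\label{lem:cross}
For every fixed $\rho\in(0,1)$,
\[
2|T|\le\rho\cD+\frac1\rho\sum_{\tame}\sum_{v\in E}\varphi(h_v(\theta))\,a_v^2+o(1)(\cN+\cD).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cube}(b), the irregular $(\theta,v)$ contribute at most $(2\cA'\cD)^{1/2}$ to $|T|$, which is negligible. Fix a regular $(\theta,v)$ and $u\in E-v$. Write $n=|Q_v(\theta)|$ and $h=h_v(\theta)\le5$.

\smallskip\noindent\emph{Telescoping.}
For $B\subseteq Q_v(\theta)$ with $|B|\le J$ we have $\theta^B_{uv}\in\Omega_u$, by Lemma~\ref{lem:glue}(a). Put
\[
D(B)=\avg_{w\in E-u-v}\nabla_w\omega_u(\theta^B_{uv}),
\]
and put $D(B)=0$ if $|B|>J$. Let $\Phi(s)$ be the mean of $D(B)$ when each member of $Q_v(\theta)$ is placed in $B$ independently with probability $s/q$. Then $b_{uv}=\Phi(0)=\int_0^1\Phi(s)\,ds-\int_0^1(1-s)\Phi'(s)\,ds$. In other words,
\begin{equation}\label{eq:tele}
b_{uv}=\sum_{|B|\le J}q^{-|B|}\alpha_{|B|}D(B)+\sum_{|B|<J}\ \sum_{F\in Q_v(\theta)\setminus B}q^{-|B|-1}\beta_{|B|}\bigl(D(B)-D(B+F)\bigr),
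\end{equation}
where for $j<J$
\[
\alpha_j=\int_0^1s^j\Bigl(1-\frac sq\Bigr)^{n-j}ds,\qquad\beta_j=\int_0^1(1-s)s^j\Bigl(1-\frac sq\Bigr)^{n-j-1}ds.
\]
The coefficient $\alpha_J$ also collects the terms of $\Phi'$ at the cut-off, and satisfies $0\le\alpha_J\le1+n/q\le5$.

The difference $D(B+F)-D(B)$ is the change in $\omega_u(\theta^B_{uv})$ on adding the pair of $F$, minus the average over $w$ of the change in $\omega_u(\theta^B_{uvw})$. For $S=\{u,v\}$ or $\{u,v,w\}$, write such a change as
\[
\omega_u(\theta^{B+F}_S)-\omega_u(\theta^B_S)=\frac12\sum_{x\in F\setminus\theta}\Bigl(\nabla_x\omega_u(\theta^{B+F}_S)+\nabla_x\omega_u(\theta^B_S+x)\Bigr).
\]
Then \eqref{eq:tele} expresses $b_{uv}$ through gradients of four kinds. We assign a \emph{charge} to each term as follows, with $j=|B|$.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|l|l|l}
&\text{gradient}&|\text{coefficient}|&\text{charge}\\\hline
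\mathrm{I}&\nabla_w\omega_u(\theta^B_{uv})&q^{-j}\alpha_j/(k-2)&q^{-j}\\
\mathrm{II}&\nabla_x\omega_u(\theta^{B+F}_{uv})&q^{-j-1}\beta_j/2&q^{-j}/(k-2)\\
\mathrm{III}&\nabla_x\omega_u(\theta^B_{uv}+x)&q^{-j-1}\beta_j/2&q^{-j}\\
\mathrm{IV}&\nabla_x\omega_u(\theta^{B+F}_{uvw}),\ \nabla_x\omega_u(\theta^B_{uvw}+x)&q^{-j-1}\beta_j/(2(k-2))&q^{-j}/(k-2)
\end{array}
\]
For a term with gradient $\nabla$, coefficient $y$ and charge $z$, we use
\begin{equation}\label{eq:amgm}
2|a_vy\nabla|\le\sigma z\nabla^2+\sigma^{-1}a_v^2\,y^2/z.
\end{equation}
We take $\sigma=\rho$ for kinds I and II, and $\sigma=k^{-1/2}$ for kinds III and IV.

\smallskip\noindent\emph{The charge on one step.}
Fix $u$ and a step $(\zeta-x,\zeta)$ of $\Omega_u$, and let $(\theta,v)$ vary. A term using this step comes with a path from $u$ to $x$. It consists of $E$ for kind I, and of $E,F$ joined at $v$ for the other kinds. Each hyperedge of the path has at most three vertices outside $\zeta$, and $|\zeta\setminus\theta|\le2J$. So if two terms use the step, tameness of either frame forces their paths to coincide.

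In particular $E$ is determined, and kinds I and II cannot both occur. The vertex $v$ is determined as well, by $E\setminus\zeta=\{u,v\}$ for kind I and by the path otherwise. For kind IV, $E\setminus\zeta$ then determines $w$. Now apply Lemma~\ref{lem:mult} with $X=\zeta\cup E$. The step receives total charge at most $1$ from kinds I and II, and at most $3$ from kinds III and IV. Thus the first terms in \eqref{eq:amgm} sum to at most $(\rho+3k^{-1/2})\cD$.

\smallskip\noindent\emph{The coefficient of $a_v^2$.}
Fix $(\theta,v)$ and sum $y^2/z$ over all $u$ and all terms. Kinds III and IV give $O(k/q)=O(1/k)$, so their total contribution to the second terms in \eqref{eq:amgm} is $O(k^{-1/2})\cA$. As $(k-1)(k-2)=2q$, kinds I and II give
\[
\frac{k-1}{k-2}\sum_{j\le J}\binom njq^{-j}\alpha_j^2+\sum_{j<J}\binom nj(n-j)q^{-j-1}\beta_j^2.
\]
We have $\binom njq^{-j}\le h^j/j!$, so the term $j=J$ is $o(1)$. For $j<J$, the powers of $1-s/q$ in $\alpha_j$ and $\beta_j$ are at most $(1+o(1))e^{-hs}$. Hence, up to $o(1)$, the display is at most
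\[
\int_0^1\!\!\int_0^1e^{-h(s+t-st)}\bigl(1+h(1-s)(1-t)\bigr)\,ds\,dt=e^{-h}\int_0^1\!\!\int_0^1e^{hst}(1+hst)\,ds\,dt=\varphi(h).
\]
Since $\cA=O(\cN+\cD)$, the lemma follows.
\end{proof}

The second purpose is to obtain a substitute for \eqref{eq:bp}. For a tame frame and $v\in E$, put
\[
Y_v(\theta)=\prod_{u\in E-v}\frac{1+e^{h_u(\theta)}}2,\qquad\widehat Y_v(\theta)=\min\{Y_v(\theta),3\}.
\]
According to \eqref{eq:bp}, a hyperedge should be nearly full less often, by the factor $Y_v$, than it would be without constraints. The next lemma proves one side of this in mean square. It resembles the replacement lemmas used for hydrodynamic limits \cite{kl99}.

\begin{lemma}\label{lem:rec}
For every fixed nondecreasing Lipschitz function $\chi:[0,\infty)\to[0,1]$,
\[
\sum_{\tame}\sum_{v\in E}\chi(h_v(\theta))\,\widehat Y_v(\theta)\,a_v^2\le\frac c2\sum_v\sum_{\eta\in\Omega_v}\chi(h_v(\eta))\,\omega_v(\eta)^2+o(1)(\cN+\cD).
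\]
\end{lemma}

\begin{proof}
For each tame $\theta$ and $v\in E$, let $Q'$ be $Q(\theta)\setminus Q_v(\theta)$, cut down arbitrarily to $4q$ members if it has more. Consider the tuples $(\theta,v,S,B)$ with $\emptyset\ne S\subseteq E-v$, $B\subseteq Q'$ and $|B|\le J$, such that every member of $B$ meets $S$. Give such a tuple the weight $\pi=2^{-m}q^{-|B|}$ and the \emph{target} $\eta'=\theta^B_{S+v}$. By Lemma~\ref{lem:glue}(a), $\eta'\in\Omega_v$. For fixed $\theta,v,S$ we have $\sum_Bq^{-|B|}\le e^4$.

\smallskip\noindent\emph{Weight leaving a frame.}
Put $n_u=|Q'\cap Q_u(\theta)|$ and $n_S=\sum_{u\in S}n_u\le4q$. The tuples with given $(\theta,v)$ have total weight
\[
2^{-m}\sum_{S\ne\emptyset}\sum_{j\le J}\binom{n_S}jq^{-j}=\prod_{u\in E-v}\frac{1+e^{n_u/q}}2+o(1).
\]
If $Q'$ was not cut down, the product is at least $e^{-m/q}Y_v$. Otherwise it is at least $\exp(\sum_un_u/(2q))=e^2>3$. So the total weight is at least $\widehat Y_v-o(1)$, and the left side of the lemma is at most $\sum\pi\chi(h_v(\theta))a_v^2+o(1)\cA$.

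\smallskip\noindent\emph{Weight arriving at a target.}
Given $v$, $\eta'$ and $E\ni v$, both $S=(E-v)\setminus\eta'$ and $\theta^B=\eta'\cup E$ are determined. By Lemma~\ref{lem:mult}, the tuples with given $(v,\eta')$ have total weight at most $\Delta2^{-m}\le c/2$. Lemma~\ref{lem:glue}(a), applied to $B+F$, shows that every $F\in Q_v(\theta)$ lies in $P_v(\eta')$. So $h_v(\theta)\le h_v(\eta')+1/q$, and
\[
\sum\pi\,\chi(h_v(\theta))\,\omega_v(\eta')^2\le\frac c2\sum_{v,\eta}\chi(h_v(\eta))\,\omega_v(\eta)^2+O(\cN/q).
\]

\smallskip\noindent\emph{Comparing the two ends.}
Both $\sum\pi a_v^2$ and $\sum\pi\omega_v(\eta')^2$ are $O(\cN+\cD)$. By Cauchy--Schwarz it remains to show that $\sum\pi(a_v-\omega_v(\eta'))^2=o(1)\cD$. Lemma~\ref{lem:cube}(a) gives
\[
\sum\pi\bigl(a_v-\omega_v(\theta_{S+v})\bigr)^2=O(\cD/k).
\]
Pass from $\theta_{S+v}$ to $\eta'$ by completing the members of $B$ in a fixed order, one vertex at a time. This path lies in $\Omega_v$ and has at most $2J$ steps.

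Fix a step $(\zeta-x,\zeta)$ of $\Omega_v$ and a hyperedge $E\ni v$; these determine $S$. For given $\theta$, the tuples whose path first completes $B_0$ and then $F$ have total weight at most $e^42^{-m}q^{-|B_0|-1}$. By Lemma~\ref{lem:mult} with $X=\zeta\cup E$, the tuples with hyperedge $E$ whose path uses the step have total weight at most $e^42^{-m}(k-1)/q$. Summing over $E$ gives $O(1/k)$. Therefore
\[
\sum\pi\bigl(\omega_v(\eta')-\omega_v(\theta_{S+v})\bigr)^2=O(J/k)\,\cD.\qedhere
\]
\end{proof}

\section{Spectral gap and a single hyperedge}

In this section we combine the two estimates with an inequality for one hyperedge. Put $h_*=1+\xi$. Then $e^{-h_*}=\xi$, and $h_*$ is the unique solution of $h=1+e^{-h}$. The tangent lines to $e^h$ and $e^{-h}$ at $h_*$ give, for all $h\ge0$,
\begin{equation}\label{eq:tangent}
\frac h{1+e^{-h}}\le\xi e^h,\qquad\xi(c_*-h)\le1+e^{-h}.
\end{equation}

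Fix $\tau\in(0,1)$ with $2(1/\tau-1)<\xi(c_*-c)$. The function $A(h)=\tau(1+e^{-h})/h$ is decreasing, and equals $1$ at some $h_0<h_*$. Fix $h_1\in(h_0,h_*)$. By these choices and \eqref{eq:tangent}, there is $\gamma\in(0,1)$, depending only on $c$, such that
\begin{equation}\label{eq:slack}
\begin{aligned}
\max\{h,\tau(1+e^{-h})\}&\le1+e^{-h}-2\gamma&&\text{for }0\le h\le h_1,\\
(\xi/\tau)(c-h)&\le1+e^{-h}-2\gamma&&\text{for }h\ge0.
\end{aligned}
\end{equation}
Let $\chi$ be $0$ on $[0,h_0]$, equal to $1$ on $[h_1,\infty)$, and linear in between. For a tame frame and $v\in E$, write $h_v=h_v(\theta)$ and define
\[
A_v=(1-\chi(h_v))\max\{1,A(h_v)\}+\chi(h_v)\,\frac\xi\tau\,(2\widehat Y_v-1).
\]

\begin{lemma}\label{lem:psd}
For every tame frame, $\bigl(\sum_{v\in E}a_v\bigr)^2+\sum_{v\in E}(A_v-1)a_v^2\ge0$.
\end{lemma}

\begin{proof}
We may assume that $A_v<1$ for some $v$. Then $(\xi/\tau)(2\widehat Y_v-1)\le A_v<1$, and since $5\xi>1$ we have $\widehat Y_v=Y_v$. We merge the other vertices of $E$ into a single spin. Put $t(h)=\log((1+e^h)/2)$, and define $\bar h>0$ by $t(\bar h)=\sum_{u\ne v}t(h_u)$. Then $2Y_v-1=e^{\bar h}$, and \eqref{eq:tangent} gives
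\begin{equation}\label{eq:product}
1>A_v\ge(\xi/\tau)e^{\bar h}\ge1/A(\bar h).
\end{equation}
Hence $h_u\le\bar h<h_0$ and $A_u=A(h_u)>1$ for all $u\ne v$.

We claim that the function
\[
t(h)\bigl(A(h)-1\bigr)=\frac{t(h)}h\,\bigl(\tau(1+e^{-h})-h\bigr)
\]
is decreasing on $(0,h_0)$. The first factor equals $\int_0^1t'(sh)\,ds$. It is at least $1/2$ and has derivative at most $1/8$, because $t'\ge1/2$ and $t''\le1/4$. The second factor lies in $(0,2)$ and has derivative at most $-1$. So the logarithmic derivative is at most $1/4-1/2$, as claimed. It follows that
\[
\sum_{u\ne v}\frac1{A_u-1}\le\sum_{u\ne v}\frac{t(h_u)}{t(\bar h)(A(\bar h)-1)}=\frac1{A(\bar h)-1}.
\]
With $s=\sum_{u\ne v}a_u$, Cauchy--Schwarz gives $\sum_{u\ne v}(A_u-1)a_u^2\ge(A(\bar h)-1)s^2$. The expression in the lemma is therefore at least $A_va_v^2+2a_vs+A(\bar h)s^2$, which is nonnegative by \eqref{eq:product}.
\end{proof}

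\begin{theorem}\label{thm:gap}
For every $c\in(0,c_*)$ there are $\gamma>0$ and $k_0$ such that the following holds for $k\ge k_0$. On every $k$-uniform linear hypergraph of maximum degree at most $c2^{k-2}$, every nonzero eigenvalue of $L$ is at least $\gamma/2$.
\end{theorem}

\begin{proof}
Substitute $\omega_u(\theta_{uv})=a_u+b_{uv}+r_{uv}$ in Lemma~\ref{lem:bochner}. The sum over frames becomes
\[
\sum_\theta\Bigl[\Bigl(\sum_va_v\Bigr)^2-\sum_va_v^2\Bigr]+2T+2\sum_\theta\sum_{u\ne v}a_vr_{uv}+\sum_\theta\sum_{u\ne v}(b_{uv}+r_{uv})(b_{vu}+r_{vu}).
\]
By Lemma~\ref{lem:cube}(b), the third term is $O((\cA\cD/k)^{1/2})$ and the fourth is $O(\cD/k)$, so both are negligible. In the first term, the frames that are not tame contribute at least $-\cA'$. Apply Lemma~\ref{lem:psd} to the tame frames, and Lemma~\ref{lem:cross} with $\rho=1/(1+\gamma)$ to $T$. This gives
\begin{equation}\label{eq:almost}
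\|Lf\|^2\ge2\cN+(1-\rho)\cD-\sum_{\tame}\sum_{v\in E}\bigl(A_v+(1+\gamma)\varphi(h_v)\bigr)a_v^2-o(1)(\cN+\cD).
\end{equation}
The coefficient of $a_v^2$ in the sum is $\Psi(h_v)+(2\xi/\tau)\chi(h_v)\widehat Y_v$, where
\[
\Psi=(1-\chi)\max\{1,A\}-(\xi/\tau)\chi+(1+\gamma)\varphi
\]
is bounded below. By \eqref{eq:convert} and Lemma~\ref{lem:rec}, the sum in \eqref{eq:almost} is at most $\sum_{v,\eta}M(h_v(\eta))\,\omega_v(\eta)^2$ plus a negligible quantity. Here $M(0)=0$, and for $h>0$
\[
M(h)=(1-\chi(h))\max\{h,\tau(1+e^{-h})\}+\chi(h)\,\frac\xi\tau\,(c-h)+(1+\gamma)(1-e^{-h}).
\]
By \eqref{eq:slack}, $M(h)\le1+e^{-h}-2\gamma+(1+\gamma)(1-e^{-h})\le2-\gamma$. So for large $k$,
\[
\|Lf\|^2\ge(\gamma-o(1))\cN+(1-\rho-o(1))\cD\ge\frac\gamma2\langle f,Lf\rangle.
\]
Taking $f$ to be an eigenfunction completes the proof.
\end{proof}

\begin{rem}
Apply the theorem to $f(\eta)=\sum_{v\in\eta}z_v$. Since $|\Omega_v|\le|\Omega|/2$, we get $\operatorname{Var}(f)\le\gamma^{-1}\sum_vz_v^2$ under the uniform measure on $\Omega$. Thus the covariance matrix of the spins has bounded norm, even at degrees where the regular hypertree has several Gibbs measures.
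\end{rem}

\section{Algorithmic implications}

\begin{definition}
The \emph{Glauber dynamics} on $\Omega$ picks a uniform vertex and, with probability $1/2$, changes its spin provided that the result is independent. An \emph{FPRAS} is a randomized algorithm that, with probability at least $3/4$, approximates $|\Omega|$ within a factor $1\pm\delta$, in time polynomial in $1/\delta$ and the size of $H$.
\end{definition}

For hardness we use the following result on two-spin systems. For a graph $G$ and $b\in(0,1)$, put $Z_G(b)=\sum_{S\subseteq V(G)}b^{|E(G[S])|}$.

\begin{theorem}[Sly and Sun \cite{ss14}]\label{thm:ss}
Let $\Delta\ge3$ and $b\in(0,1)$. Suppose that the derivative of the map $R\mapsto\bigl((1+bR)/(1+R)\bigr)^{\Delta-1}$ at its positive fixed point has absolute value greater than $1$. Then, unless $\mathrm{NP}=\mathrm{RP}$, there is no FPRAS for $Z_G(b)$ on $\Delta$-regular graphs.
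\end{theorem}

\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1)$ there is $k_0$ such that the following holds for each $k\ge k_0$. Consider $k$-uniform linear hypergraphs with $n$ vertices and maximum degree at most $\Delta$.
\begin{itemize}
\item[$(i)$] If $\Delta\le(\kappa-\epsilon)2^k$, then from any start the Glauber dynamics is within total variation distance $\delta$ of uniform after $O_\epsilon(n^2+n\log(1/\delta))$ steps, and there is an FPRAS for the number of independent sets.
\item[$(ii)$] If $\Delta\ge(\kappa+\epsilon)2^k$, then there is no FPRAS for the number of independent sets unless $\mathrm{NP}=\mathrm{RP}$.
\end{itemize}
\end{theorem}

\begin{proof}
$(i)$ The transition matrix is $I-L/(2n)$. It is irreducible and has nonnegative spectrum. By Theorem~\ref{thm:gap} with $c=c_*-4\epsilon$, its spectral gap is at least $\gamma/(4n)$. Since $|\Omega|\le2^n$, it suffices to run $\lceil(4n/\gamma)\log(2^n/\delta)\rceil$ steps.

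Deleting a vertex $v$ together with its hyperedges preserves the hypotheses. It multiplies $|\Omega|$ by $\mathbb P(v\notin\eta)$, which is at least $1/2$. Deleting the vertices in turn and estimating these $n$ probabilities by sampling gives an FPRAS, as in \cite{jvv86}.

$(ii)$ We may take $\Delta=\lceil c2^{k-2}\rceil$, where now $c=c_*+4\epsilon$. Following \cite{qw24}, enlarge each edge of a simple $\Delta$-regular graph $G$ by $k-2$ new vertices of its own. The resulting hypergraph is linear and has maximum degree $\Delta$. It has exactly $2^{(k-2)|E(G)|}Z_G(b)$ independent sets, where $b=1-2^{-(k-2)}$.

Write the fixed point in Theorem~\ref{thm:ss} as $R=e^{-h}$, and put $p=1/(1+e^h)$. Then $h=-(\Delta-1)\log(1-(1-b)p)$, and the derivative has absolute value
\[
\frac{(\Delta-1)(1-b)\,p(1-p)}{1-(1-b)p}.
\]
As $k\to\infty$, $h$ tends to the solution $h_c$ of $h(1+e^h)=c$, and the display tends to $h_c/(1+e^{-h_c})$. Since $h_*(1+e^{h_*})=c_*<c$, we have $h_c>h_*$. So the limit exceeds $1$, and Theorem~\ref{thm:ss} applies for large $k$.
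\end{proof}

\section{Remarks and conclusion}

\noindent\emph{On the worst case:} The hard instances have only two vertices of large degree in each hyperedge. Lemma~\ref{lem:psd} explains why nothing is asymptotically worse: spreading a field over several vertices of a hyperedge never destabilizes the system more than placing it on one. So the threshold is still governed by an infinite tree. It is the ordinary $\Delta$-regular tree with a weak pairwise repulsion, and not the regular hypertree.

\medskip
\noindent\emph{On what is not proved:} Our threshold is asymptotic in $k$. We have not computed $k_0$, and we do not determine the exact critical degree for any fixed $k\ge3$. The counting algorithm is randomized, and we do not know a deterministic one in the same range. We also expect the mixing time to be $O(n\log n)$, which a spectral gap alone does not give.

\medskip
\noindent\emph{Conclusion:} We have shown that approximate counting of independent sets in $k$-uniform linear hypergraphs has its threshold at maximum degree $(\kappa+o(1))2^k$, larger than the uniqueness threshold of the hypertree by a factor of order $k$. A recursion resembling that of the CD hypertree is useful in this range when it is applied to one configuration at a time and measured in mean square.

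\begin{thebibliography}{99}

\bibitem{bgggs19} I. Bez\'akov\'a, A. Galanis, L. A. Goldberg, H. Guo and D. \v Stefankovi\v c, \emph{Approximation via correlation decay when strong spatial mixing fails}, SIAM J. Comput. 48 (2019).

\bibitem{bdk08} M. Bordewich, M. Dyer and M. Karpinski, \emph{Path coupling using stopping times and counting independent sets and colorings in hypergraphs}, Random Structures Algorithms 32 (2008).

\bibitem{bcdp06} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. 232 (2006).

\bibitem{cccyz25} X. Chen, Z. Chen, Z. Chen, Y. Yin and X. Zhang, \emph{Rapid mixing on random regular graphs beyond uniqueness}, FOCS 2025.

\bibitem{fgwwy23} W. Feng, H. Guo, C. Wang, J. Wang and Y. Yin, \emph{Towards derandomising Markov chain Monte Carlo}, FOCS 2023.

\bibitem{gsv16} A. Galanis, D. \v Stefankovi\v c and E. Vigoda, \emph{Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models}, Combin. Probab. Comput. 25 (2016).

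\bibitem{gjmpps26} A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins and L. Schiller, \emph{A simple proof of rapid mixing on random regular graphs beyond uniqueness}, preprint, 2026.

\bibitem{gro75} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975).

\bibitem{hsz19} J. Hermon, A. Sly and Y. Zhang, \emph{Rapid mixing of hypergraph independent sets}, Random Structures Algorithms 54 (2019).

\bibitem{jpps26} M. Jenssen, W. Perkins, A. Potukuchi and M. Simkin, \emph{Non-existence probabilities and lower tails in the critical regime via Belief Propagation}, arXiv:2604.04652.

\bibitem{jvv86} M. Jerrum, L. Valiant and V. Vazirani, \emph{Random generation of combinatorial structures from a uniform distribution}, Theoret. Comput. Sci. 43 (1986).

\bibitem{kl99} C. Kipnis and C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{kko13} Y. Kondratiev, T. Kuna and N. Ohlerich, \emph{Spectral gap for Glauber type dynamics for a special class of potentials}, Electron. J. Probab. 18 (2013).

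\bibitem{ll15} J. Liu and P. Lu, \emph{FPTAS for counting monotone CNF}, SODA 2015.

\bibitem{nt07} C. Nair and P. Tetali, \emph{The correlation decay (CD) tree and strong spatial mixing in multi-spin systems}, arXiv preprint, 2007.

\bibitem{qw24} G. Qiu and J. Wang, \emph{Inapproximability of counting independent sets in linear hypergraphs}, Inform. Process. Lett. 184 (2024).

\bibitem{qwz22} G. Qiu, Y. Wang and C. Zhang, \emph{A perfect sampler for hypergraph independent sets}, ICALP 2022.

\bibitem{ss14} A. Sly and N. Sun, \emph{Counting in two-spin models on $d$-regular graphs}, Ann. Probab. 42 (2014).

\bibitem{wei06} D. Weitz, \emph{Counting independent sets up to the tree threshold}, STOC 2006.

\end{thebibliography}

\end{document}
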